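\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{thmN}{Normalization Theorem}
\newtheorem*{thmR}{Rigidity Theorem}
\newtheorem*{corS}{Saddle Corollary}
\newtheorem*{corH}{Hopf Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem*{problem*}{Problem}
\newtheorem{defn}[lem]{Definition}
\newtheorem{example}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\cc}{\mathbb{C}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\DD}{\mathrm{D}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\OO}{\mathrm{O}}
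\newcommand{\eps}{\varepsilon}
\newcommand{\fw}{{\rightarrow}}
\newcommand{\bw}{{\leftarrow}}
\newcommand{\per}{\mathfrak{P}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\bq}{\mathbf{q}}

\begin{document}

\title[Normal forms and universal unfoldings]{Analytic normal forms and universal unfoldings for parabolic germs and resonant saddles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give explicit convergent normal forms for parabolic germs of any codimension $k$, and for all their holomorphic unfoldings. Each unfolding is conjugate, holomorphically on a full neighborhood of the parameter, to the period map of a differential equation obtained from Kostov's model by adding $2k$ free power series in one variable. For a given large value of an integer twist, the equation is unique up to rotations of order $k$ and translations of time. No sector in parameter space and no compatibility condition is involved. We deduce orbital normal forms, unique up to diagonal linear maps, for all planar resonant saddles and their unfoldings, as well as a convergent orbital normal form for real-analytic Hopf bifurcations of any order.
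\end{abstract}

\maketitle

\section{Introduction}

Parabolic germs of the complex line were classified by G.~\textsc{Birkhoff}~\cite{Bir}, J.~\textsc{Écalle}~\cite{Eca75} and S.~\textsc{Voronin}~\cite{Vor}, and resonant saddles by J.~\textsc{Martinet} and J.-P.~\textsc{Ramis}~\cite{MR83}. The invariants are functions obtained by a transcendental process, and the classification does not come with a list of models. The purpose of this article is to write such a list, and to show that it also contains every unfolding of these singularities.

\subsection{Unfoldings and the normal form problem}

A \textbf{parabolic germ of codimension} $k\geq1$ is a germ $f_0(z)=z+\alpha z^{k+1}+\cdots$ with $\alpha\neq0$. An \textbf{unfolding} of $f_0$ is a family $f_\eps(z)$, holomorphic near $(z,\eps)=(0,0)$. The number of parameters is arbitrary, possibly zero, and no genericity is assumed. A \textbf{conjugacy} between unfoldings is a holomorphic family $h_\eps(z)$ intertwining them, with $h_0(0)=0$ and $h_0'(0)\neq0$. Unfoldings and conjugacies are \textbf{marked} if they fix $0$ for every $\eps$.

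For vector fields of the line, V.~\textsc{Kostov}~\cite{Kos} proved that every unfolding is induced from
\begin{equation}\label{eq:kostov}
\frac{z^{k+1}+c_{k-1}z^{k-1}+\cdots+c_0}{1+\mu z^k}\,\frac{\partial}{\partial z},
\end{equation}
and this happens in an essentially unique way (see~\cite{KR}). For diffeomorphisms the time-$1$ map of~\eqref{eq:kostov} is only a formal model. Complete invariants of unfoldings were found in~\cite{MRR,Rib,Rou}. They live on sectors in parameter space, and they are not free: for $k=1$, C.~\textsc{Christopher} and C.~\textsc{Rousseau}~\cite{CR} characterized the realizable ones by a transcendental compatibility condition.

\begin{problem*}
To extend Kostov's theorem to diffeomorphisms: to find an explicit family, with free convergent coefficients, from which every unfolding of a parabolic germ is induced holomorphically and in an essentially unique way.
\end{problem*}

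\subsection{Statement of the main results}

We treat the unmarked case $\nu:=0$ and the marked case $\nu:=1$ together, and set $L:=\{\nu,\ldots,\nu+k-1\}$. Pick an integer $N$, called the \textbf{twist}, and two integers $N_+,N_-\in[N,N+k]$. (They need to differ only for the application to saddles.) Define
\[
w_\pm:=z^{N_\pm}\ee^{\mp2\ii\pi s},\qquad r(b):=\left(\frac bN\right)^{N/k}\quad(b>0).
\]
Let $a=(\mu,c,\phi)$, where $\mu\in\cc$, $c=(c_l)_{l\in L}\in\cc^k$ and $\phi=(\phi_l^\pm)_{l\in L}$ consists of $2k$ convergent series in one variable vanishing at $0$. To $a$ we attach the $1$-periodic equation
\begin{equation*}\tag{$E_a$}
\frac{\dd z}{\dd s}=\frac{z^{k+1}+\sum_{l\in L}\bigl(c_l+\phi_l^+(w_+)+\phi_l^-(w_-)\bigr)z^l}{1+\mu z^k}.
\end{equation*}
We write $\Sigma_a^\tau$ for its flow from time $0$ to time $\tau\in\cc$, and $F_a:=\Sigma_a^1$ for its \textbf{period map}.

\begin{defn}
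A holomorphic family $a(\eps)$ is \textbf{admissible} if $c(0)=0$ and if, for small $\eps$, each $\phi_l^\pm$ is holomorphic and bounded by $1$ on the disc $\{|w|<r(15)\}$.
\end{defn}

\begin{thmN}
Let $f_\eps$ be an unfolding of a parabolic germ of codimension $k$. For every large enough $N$ there exist an admissible family $a(\eps)$ and a conjugacy $h_\eps$ such that
\[
h_\eps\circ F_{a(\eps)}=f_\eps\circ h_\eps .
\]
When $\nu=1$ the unfolding is assumed marked, and then so is $h_\eps$.
\end{thmN}

Two operations preserve the shape of $(E_a)$. The time translation $a\mapsto a^\tau$ replaces $\phi_l^\pm(w)$ by $\phi_l^\pm(\ee^{\mp2\ii\pi\tau}w)$, and $\Sigma_a^\tau$ conjugates $F_a$ to $F_{a^\tau}$. For $\omega^k=1$ the rotation $z\mapsto\omega z$ sends $(E_a)$ to $(E_{\omega_*a})$, whose coefficients are $\mu$, $\omega^{1-l}c_l$ and $\omega^{1-l}\phi_l^\pm(\omega^{-N_\pm}w)$. There is no other redundancy.

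\begin{thmR}
Fix $k$ and $\mu_0\in\cc$, and let $N$ be large enough. Let $a(\eps)$ and $\tilde a(\eps)$ be admissible, with $\mu(0)=\mu_0$. If $h_\eps\circ F_{a(\eps)}=F_{\tilde a(\eps)}\circ h_\eps$ for some conjugacy $h_\eps$ (marked when $\nu=1$), then there exist a $k^{\text{th}}$ root of unity $\omega$ and a holomorphic germ $\tau(\eps)$ such that
\[
\tilde a=\omega_*(a^{\tau}),\qquad h_\eps=\omega\,\Sigma_{a(\eps)}^{\tau(\eps)}.
\]
\end{thmR}

\begin{rem}
~
\begin{enumerate}
\item Classes of unfoldings are thus described by arbitrary holomorphic maps $\eps\mapsto a(\eps)$, subject only to $c(0)=0$ and to a bound.
\item As in~\cite{Tey20}, the least usable twist depends on the object to be normalized, and uniqueness is asserted only under the bound on $\phi$.
\end{enumerate}
\end{rem}

\subsubsection{About the twist}

Along the solutions of the autonomous model the function $w_\pm$ has critical points, located where $|z|^k\approx2\pi/N$. The Stokes phenomenon of $(E_a)$ is created there. The constant $15$ is chosen between $2\pi$ and $2\pi\ee\approx17.08$. The lower bound puts the critical points inside the domain of the equation. The upper bound ensures that the corresponding orbits lie where a given modulus is exponentially close to trivial.

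\subsubsection{Link with earlier normal forms}

The idea of a large auxiliary parameter comes from J.~\textsc{Écalle}'s spherical synthesis~\cite{Eca05} and from L.~\textsc{Teyssier}'s spherical normal forms~\cite{Tey20}, which are the starting point of this work. These constructions select one germ in each class. The germ is computed from its modulus, it is not given by a formula with free coefficients, and unfoldings are not considered.

Explicit forms are known for \emph{unilateral} moduli, those for which every other horn map is trivial. They were obtained for saddle-nodes with an analytic center manifold by F.~\textsc{Loray}~\cite{Lor} and by R.~\textsc{Schäfke} and L.~\textsc{Teyssier}~\cite{ST}, then unfolded by C.~\textsc{Rousseau} and L.~\textsc{Teyssier}~\cite{RT}. They correspond roughly to $\phi^-=0$, and series in a monomial like $w_+$ already appear in~\cite{ST,RT}. In that case the modulus depends on the coefficients in a triangular way. This structure is lost when $\phi^+$ and $\phi^-$ interact.

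For saddles, \cite{Lor} gives a general form which is not unique. The preprint~\cite{Tey22} states unique forms for all resonant saddles, without parameters, with a perturbation in $y\,\cc[u]\{y\}$ where $u$ is the resonant monomial. As observed in its Section~1.5, these foliations are pull-backs of saddle-nodes in the variables $(u,y)$. The latter have the analytic center manifold $\{y=0\}$, so that their strong holonomy is unilateral~\cite{MR82}. As far as we can see, these forms therefore reach only unilateral moduli. We do not use the results of~\cite{Tey20,Tey22}.

\subsection{Resonant saddles}

Let $p,q$ be coprime positive integers. A planar holomorphic vector field with eigenratio $-p/q$ is a \textbf{resonant saddle of codimension} $k$ if the holonomy of its separatrix with multiplier $\ee^{-2\ii\pi p/q}$ has a parabolic $q^{\text{th}}$ iterate of codimension $kq$. Choose $N_\pm\in[N,N+q]$ with $pN_\pm\equiv\pm1\pmod q$, and define the monomials
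\[
u:=x^py^q,\qquad w_\pm:=x^{(pN_\pm\mp1)/q}\,y^{N_\pm}.
\]
Below, admissibility refers to the radius $(15/N)^{N/(kq)}$.

\begin{corS}
Let $X_\eps$ be a holomorphic family unfolding a $p:q$ resonant saddle of codimension $k$. For every large enough $N$ it is orbitally equivalent, holomorphically in $(x,y,\eps)$, to an admissible family
\begin{equation}\label{eq:saddle}
2\ii\pi(1+\mu u^k)\left(qx\partial_x-py\partial_y\right)+\Bigl(u^k+\sum_{j=0}^{k-1}\bigl(c_j+\phi_j^+(w_+)+\phi_j^-(w_-)\bigr)u^j\Bigr)y\partial_y .
\end{equation}
Two such families are orbitally equivalent by a map preserving each axis if, and only if, they differ by a linear map $(x,y)\mapsto(\alpha(\eps)x,\beta(\eps)y)$ with $(\alpha^p\beta^q)^k=1$.

Moreover, every marked unfolding of a germ with multiplier $\ee^{-2\ii\pi p/q}$, whose $q^{\text{th}}$ iterate has codimension $kq$, is conjugate to the holonomy of such a family for large $N$.
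\end{corS}

The last assertion is an explicit and parametric version, at a resonance, of a theorem of R.~\textsc{Pérez-Marco} and J.-C.~\textsc{Yoccoz}~\cite{PY}. We only deal with foliations: the time parameterization of $X_\eps$ is not normalized here.

\begin{example}
For $p=q=k=1$ we have $u=xy$ and the normal form reads
\[
2\ii\pi(1+\mu u)(x\partial_x-y\partial_y)+\bigl(u+c+\phi^+(u^Ny)+\phi^-(u^Nx)\bigr)y\partial_y .
\]
The formal normal form is completed by two half-lines of monomials.
\end{example}

\subsection{Real case}

A weak focus has order $k$ if its return map has codimension $2k$.

\begin{corH}
Let $X_\eps$ be a real-analytic family of planar vector fields unfolding a weak focus of order $k$. For every large enough odd $N$, a change of coordinates which is real-analytic in the variables and the parameters sends its orbits to the integral curves of
\[
2\pi\frac{\dd\rho}{\dd\theta}=\rho\,\frac{\rho^{2k}+\sum_{j=0}^{k-1}\bigl(c_j+2\Re\,\phi_j(\rho^N\ee^{\ii\theta})\bigr)\rho^{2j}}{1+\mu\rho^{2k}}.
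\]
Here $(\rho,\theta)$ are polar coordinates, $\mu(\eps)$ and $c_j(\eps)$ are real-analytic with $c_j(0)=0$, and each $\phi_j(w)$ is holomorphic in $(\eps,w)$ and vanishes at $w=0$.
\end{corH}

\subsection{Structure of the article and summary of the proofs}

\begin{enumerate}
\item Section~\ref{sec:sectorial} recalls the horn maps $\psi$ and builds sectorial first-integrals of $(E_a)$ on large domains.
\item The domain of the horn maps of $F_a$ moves with $a$, so that the map $\phi\mapsto\psi$ cannot be inverted directly between fixed Banach spaces. In Section~\ref{sec:reduction} we label the leaves by the critical value of $w_\pm$ instead. In this coordinate $\log\psi'$ depends holomorphically on $\phi$, with a loss of half a derivative.
\item In Section~\ref{sec:synthesis} we show that the linear part loses exactly that half derivative. The contraction principle then normalizes a single germ.
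\item Section~\ref{sec:unfoldings} deals with unfoldings. We first solve the problem as a formal series in $\eps$. This series satisfies an overdetermined system involving only finitely many iterates, whose linearization is left-invertible, hence it converges. The dynamics near the bifurcating fixed points is never used.
\item The corollaries follow in Section~\ref{sec:corollaries} from rigidity and path lifting.
\end{enumerate}

\subsection{Notations}

\begin{itemize}
\item We fix $k$ and $\mu_0$, and $N$ is always large. The letter $C$ and the $\OO(\cdot)$ terms in $N$ involve constants depending only on $k$ and $\mu_0$.
\item A quantity is \textbf{moderate} if it is at most $N^C$. It is \textbf{small enough} if it is at most $N^{-C}$ for a suitably large $C$.
\item For $b\in[8,16]$ we denote by $\mathcal N_b$ the Banach space of those $\phi$, with $\phi_l^\pm=\sum_{n\geq1}\phi_{l,n}^\pm w^n$, for which
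\[
\|\phi\|_b:=\sum_{l,\pm,n}n\,|\phi_{l,n}^\pm|\,r(b)^n<\infty .
\]
If $\phi$ is bounded by $1$ on $\{|w|<r(b+1)\}$ then $\|\phi\|_b$ is exponentially small in $N$.
\item We set $\mathcal A_b:=\cc\times\cc^k\times\mathcal N_b$ and $\|a\|_b:=|\mu-\mu_0|+|c|+\|\phi\|_b$. We identify $\phi$ with $(\mu_0,0,\phi)$.
\item The derivative of $a\mapsto F_a$ in a direction $\dot a$ is written $\dot F$.
\item $R:=N/(2\pi k)$ and $\hh_b:=\{\Im\zeta>R\ln(2\pi\ee/b)\}$.
\item $D_\rho$ is the disc $\{|z|<\rho\}$, and $\sharp$ stands for one of the symbols $\bw$, $\fw$.
\item $\delta>0$ is a small absolute constant, chosen in Section~\ref{subsec:coord}. We put $\delta^\fw:=\delta$ and $\delta^\bw:=-\delta$.
\end{itemize}

\section{Sectorial first-integrals}\label{sec:sectorial}

\subsection{Basic material on horn maps}

The formal model and its time function are
\[
X_0:=\frac{z^{k+1}}{1+\mu_0z^k}\frac\partial{\partial z},\qquad t(z):=-\frac1{kz^k}+\mu_0\log z .
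\]
A germ $F$ is \textbf{prepared} if it agrees with the time-$1$ map of $X_0$ up to $\OO(z^{2k+2})$. This is the case of every $F_\phi$.

We call \textbf{horns} the $2k$ directions along which $-z^{-k}$ is imaginary. A horn is upper or lower according to the sign of the imaginary part. We fix a determination of $\log z$ near each horn, and continue it to the two adjacent petals. The conjugation $(z,s)\mapsto(\bar z,\bar s)$ exchanges upper with lower horns and $w_+$ with $w_-$, while replacing $\mu_0$ by $\bar\mu_0$. \emph{All constructions are written for an upper horn, and carried to lower horns by this symmetry.} Conditions on horn maps always refer to the whole collection.

We use the following classical facts~\cite{Eca75,Vor}, see also~\cite[\S21]{IY}.

\begin{enumerate}
\item[(F1)] Every parabolic germ of codimension $k$ is polynomially conjugate to a prepared germ, for a unique $\mu_0$. A conjugacy between prepared germs has the form $\omega(z+\tau z^{k+1}+\cdots)$ with $\omega^k=1$.
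\item[(F2)] For prepared $F$ the Fatou coordinates
\[
\Phi^\fw:=\lim_{n\to+\infty}(t\circ F^{\circ n}-n),\qquad\Phi^\bw:=\lim_{n\to+\infty}(t\circ F^{\circ-n}+n)
\]
exist on the attracting and repelling petals respectively, with $\Phi^\sharp=t+\OO(z)$. In an upper horn, the \textbf{horn map} $\psi:=\Phi^\fw\circ(\Phi^\bw)^{\circ-1}$ is holomorphic for large $\Im\zeta$ and
\begin{equation}\label{eq:horn}
\psi(\zeta)=\zeta+\sum_{n\geq1}\psi_n\ee^{2\ii\pi n\zeta}.
\end{equation}
The point $(\Phi^\bw)^{\circ-1}(\zeta)$ has a complete orbit $(z_n(\zeta))_{n\in\zz}$, which tends uniformly to $0$ as $\Im\zeta\to+\infty$.
\item[(F3)] Prepared germs satisfy $h\circ F=\tilde F\circ h$ for some $h=z+\tau z^{k+1}+\cdots$ if, and only if, $\tilde\psi=\psi^\tau$, where $\psi^\tau(\zeta):=\psi(\zeta-\tau)+\tau$. Then $\tilde\Phi^\sharp\circ h=\Phi^\sharp+\tau$.
\end{enumerate}

We write $\psi_\phi$ for the horn maps of $F_\phi$. Since $\Sigma^\tau_\phi=z+\tau z^{k+1}+\cdots$ we have $\psi_{\phi^\tau}=\psi_\phi^\tau$. We set $|\psi|_b:=\sup_{\hh_b}|\log\psi'|$ when $\psi$ is holomorphic on $\hh_b$.

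\subsection{The linearized conjugacy equation}

For prepared $F$ let $\mathcal Du:=u\circ F-F'u$. The \textbf{period} of a germ $\df=\OO(z^{2k+2})$ in a horn is
\[
\per(\df)(\zeta):=\sum_{n\in\zz}(\Phi^\fw)'(z_{n+1})\,\df(z_n),\qquad z_n=z_n(\zeta).
\]

\begin{lem}\label{lem:period}
~
\begin{enumerate}
\item The equation $\mathcal Du=\df$ has a holomorphic solution $u=\OO(z^{k+2})$ if, and only if, $\per(\df)=0$ in all horns. This solution is unique.
\item If $F+\eta\df+\OO(\eta^2)$ is a holomorphic family of prepared germs, then $\per(\df)$ is the derivative of its horn map at $\eta=0$. In particular $\per(\df)$ is $1$-periodic and vanishes at the end of the horn.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\df^\sharp:=\bigl((\Phi^\sharp)'\circ F\bigr)\df$ is $\OO(|t|^{-1-1/k})$. Hence the only solutions of $U\circ F-U=\df^\sharp$ tending to $0$ in the respective petals are
\[
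U^\fw:=-\sum_{n\geq0}\df^\fw\circ F^{\circ n},\qquad U^\bw:=\sum_{n<0}\df^\bw\circ F^{\circ n},
\]
and they are $\OO(z)$. We have $\per(\df)=\psi'U^\bw-U^\fw$. The functions $U^\sharp/(\Phi^\sharp)'$ are the only sectorial solutions of $\mathcal Du=\df$ which are $\OO(z^{k+2})$, and they glue exactly when the periods vanish. For~(2), differentiating $\Phi^\sharp\circ F=\Phi^\sharp+1$ shows that the variation of $\Phi^\sharp$ is $-U^\sharp$.
\end{proof}

At $F=F_\phi$ the leading terms in $z$ are
\[
\mathcal Dz^j=(j-k-1)z^{j+k}+\cdots,\qquad\partial_{c_l}F=z^l+\cdots,\qquad\partial_\mu F=-z^{2k+1}+\cdots,
\]
while $\partial_\phi F=\OO(z^N)$. This proves the next lemma.

\begin{lem}\label{lem:jets}
The map sending $\bigl(u=\sum_{j=\nu}^ku_jz^j,\dot\mu,\dot c\bigr)$ to $\mathcal Du+\dot F$ modulo $z^{2k+2}$ is an isomorphism onto $z^\nu\cc[z]/(z^{2k+2})$. Neither $\dot\phi$ nor the terms of $u$ of order greater than $k$ contribute to this jet.
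\end{lem}

\subsection{First-integrals of the normal form}

In an upper horn we use $t$ as a coordinate on $\{\Im t>R/3\}$. Equation $(E_a)$ becomes $\dd t/\dd s=1+g$, and for $a=\phi$
\[
g=\sum_{l\in L}\bigl(\phi_l^+(w_+)+\phi_l^-(w_-)\bigr)z^{l-k-1}.
\]
Since $z^{-k}=-kt+\OO(\ln|t|)$ we have
\begin{equation}\label{eq:level}
\max|w_\pm|\leq N^Cr(\beta),\qquad\text{where }\beta=\beta(t,s):=\frac{2\pi R}{|t|}\ee^{|\Im s|/R}.
\end{equation}
When $|t|\leq2R$ we also have $r(\beta)\leq N^C\max|w_\pm|$.

Fix $b\in[8,16]$. Let $\mathcal U^\fw$ be the set of $(t,s)$ such that $\Im t>R/2$, $|\Im s|<2R$ and $\beta(t+x,s)<b-\delta^2$ for all $x\geq0$. Define $\mathcal U^\bw$ in the same way with $x\leq0$. Both sets contain
\[
\mathcal H:=\{\Im t>0.96R,\ |\Im s|<0.02R\},
\]
on which $\beta<7$.

\begin{lem}\label{lem:integrals}
Let $\|\phi\|_b$ be small enough.
\begin{enumerate}
\item The solution of $(E_\phi)$ through a point of $\mathcal U^\fw$ exists for all positive real increments of $s$, and $t-s$ has a limit $\Phi^\fw(t,s)$ along it. The same holds on $\mathcal U^\bw$ for negative increments. The functions $\Phi^\sharp$ are first-integrals, holomorphic in $(t,s,\phi)$. The difference $\Phi^\sharp-(t-s)$ is $1$-periodic in $s$ and bounded by $N^C\|\phi\|_b$.
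\item The map $\psi_\phi$ extends to $\hh_{b-1}$, holomorphically in $(\zeta,\phi)$, and $|\psi_\phi|_{b-1}\leq N^C\|\phi\|_b$.
\item On $\mathcal H$ we have $\Phi^\fw=\psi_\phi\circ\Phi^\bw$. For $\Im\zeta>0.99R$ the set $\{\Phi^\bw=\zeta\}\cap\mathcal H$ is the graph of a solution over the whole strip $\{|\Im s|<0.02R\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Within distance $1$ of the half-line $(t+x,s+x)$ we have $|w_\pm|<r(b)$ by~\eqref{eq:level}. Therefore
\[
|g|\leq C\|\phi\|_b\,|t|^2\,\frac{\max|w_\pm|}{r(b)}\leq N^C\|\phi\|_b\,|t|^{-2},
\]
where for $|t|>6R$ we used $r(\beta)/r(b)\leq(6R/|t|)^4$. The total variation of $t-s$ is then at most $N^C\|\phi\|_b<1$. Thus the solution never leaves this neighborhood, and the limit is locally uniform.

(2) Let $0\leq\sigma\leq R\ln\frac{b-1}{2\pi}$. The half-plane $\{\Im t>R-3,\ s=\ii\sigma\}$ lies in $\mathcal U^\fw\cap\mathcal U^\bw$. By~(1) the map $\Phi^\fw(\cdot,s)\circ\Phi^\bw(\cdot,s)^{\circ-1}$ is defined for $\Im\zeta>R-\sigma-1$, and is $N^C\|\phi\|_b$-close to the identity. It does not depend on $s$, because both functions are first-integrals. For $s=0$ they are the Fatou coordinates of $F_\phi$, so that this map is $\psi_\phi$. Take the largest $\sigma$ and apply Cauchy's estimate.

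(3) The identity holds near $\{s=0\}$, and $\Phi^\bw(\mathcal H)\subset\hh_7$, so that it holds on $\mathcal H$. The last claim follows from the bound in~(1).
\end{proof}

We will need a version of these first-integrals which survives unfolding. Let $\bq=(t,s)$ range in a compact subset of $\mathcal U^\fw$, and let $m$ be a large integer. Follow the solution through $\bq$ along the segment from $s$ to $s+m$, then along the segment from $s+m$ to $m$. Call $\pi^\fw(\bq)$ the final value of $z$. Define $\pi^\bw$ on $\mathcal U^\bw$ likewise, with $-m$. These values tend to $0$ as $m\to\infty$ and, in terms of the Fatou coordinates of $F_\phi$,
\begin{equation}\label{eq:pi}
\Phi^\fw(\pi^\fw(\bq))=\Phi^\fw(\bq)+m,\qquad\Phi^\bw(\pi^\bw(\bq))=\Phi^\bw(\bq)-m .
\end{equation}
Indeed, increasing $m$ by $1$ composes $\pi^\sharp$ with $F_\phi^{\circ\pm1}$, and the variation of $t-s$ along the second segment tends to $0$ as $m\to\infty$. For fixed $m$ the same paths define first-integrals $\pi_a^\sharp$ of $(E_a)$ for all $a$ close to $\phi$ in $\mathcal A_b$. They are holomorphic in $(\bq,a)$.

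\section{Reduction}\label{sec:reduction}

Here we express the condition $\psi_\phi=\psi$ as a holomorphic equation between fixed Banach spaces. The level $b\in[8,16]$ is arbitrary. Objects built for different levels are restrictions of one another.

\subsection{Coordinates near the critical points}\label{subsec:coord}

Let $M:=(N_+-2\ii\pi\mu_0)/k$. Each upper horn contains one solution $z_*$ of $z_*^k=2\ii\pi/(kM)$. With $y:=(z_*/z)^k$ we have
\[
\Theta(z):=N_+\log z-2\ii\pi t(z)=\Theta(z_*)+M(y-1-\log y).
\]
Define $\xi$ near $y=1$ by $\xi^2=1+\log y-y$ and $y=1-\ii\sqrt2\,\xi+\cdots$. We use the coordinates $(\xi,v)$, where $v:=\log w_+=N_+\log z-2\ii\pi s$. Then
\begin{equation}\label{eq:chart}
t=\ii Ry+\OO(\ln N),\qquad t-s=T_0(v+M\xi^2),\qquad T_0(v):=\frac{v-\Theta(z_*)}{2\ii\pi}.
\end{equation}
Since $\Re\Theta(z_*)=\ln r(2\pi\ee)+\OO(\ln N)$, we have
\begin{equation}\label{eq:height}
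\Im T_0(v)=R\ln(2\pi\ee/b')+\OO(\ln N)\qquad\text{when }|\ee^v|=r(b').
\end{equation}
Using~\eqref{eq:chart} and $w_+w_-=z^{N_++N_-}$, we fix $\delta$ so small that for large $N$:
\begin{itemize}
\item if $|\xi|\leq4\delta$ then $|t-\ii R|<0.01R$;
\item if moreover $|w_+|>r(2\pi)\ee^{-2|M|\delta^2}$ then $|w_-|<r(7)$;
\item if $|\xi-\delta^\sharp|\leq2/N$ then $\Re t$ has the sign of $\delta^\sharp$.
\end{itemize}

\subsection{Crossing a critical point}

Let $\mathcal W_b$ be the Banach algebra of Laurent series $\sum u_nw^n$ on the annulus $\{r(2\pi)\leq|w|\leq r(b)\}$, with norm
\[
\sum_{n\in\zz}(1+|n|)^{1/2}\,|u_n|\max\{r(2\pi)^n,r(b)^n\}.
\]
We regard them as periodic functions of $v$ through $w=\ee^v$. A function holomorphic and bounded by $1$ on $\{r(2\pi)/2<|w|<2r(b)\}$ has norm at most $C$. We denote by $\Pi$ the projection onto the powers $n\geq1$, and set $\mathcal Y_b:=(\Pi\mathcal W_b)^{2k}$, with one factor for each horn.

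For the model, the leaf on which $\log w_+$ has critical value $v$ contains the arc of steepest descent $x\mapsto(x,v-Mx^2)$. This arc persists, as stated by the next lemma, proved in Section~\ref{subsec:proofs}.

\begin{lem}\label{lem:crossing}
For $\|a\|_b$ small enough there exist $\xi^\bw,\xi^\fw,J\in\mathcal W_b$, holomorphic in $a\in\mathcal A_b$, with
\[
\|\xi^\sharp-\delta^\sharp\|+\|J\|\leq N^C\|a\|_b
\]
and the following property. For $\ee^v$ inside the annulus, the points $\bq^\sharp(v):=(\xi^\sharp(v),v-M\delta^2)$ are joined in a leaf of $(E_a)$ by an arc
\[
x\in[-\delta,\delta]\longmapsto\bigl(x+\OO(N^C\|a\|_b),\,v-Mx^2\bigr).
\]
The holonomy along this arc, between the transversals $\{\xi=\mathrm{cst}\}$ parameterized by the second coordinate, has derivative $\ee^{J(v)}$.
\end{lem}

Let $K^\sharp$ be first-integrals defined near $\bq^\sharp(v)$, with $2\ii\pi\,\partial_vK^\sharp$ close to $1$. Set
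\begin{equation}\label{eq:Lambda}
\Lambda_a[K^\bw,K^\fw](v):=J(v)+\log\frac{(\partial_vK^\fw)(\bq^\fw(v))}{(\partial_vK^\bw)(\bq^\bw(v))}.
\end{equation}
If $K^\fw=\chi\circ K^\bw$ after continuation along the arc, then the chain rule gives
\begin{equation}\label{eq:chain}
\Lambda_a[K^\bw,K^\fw]=\log\chi'\circ K^\bw\circ\bq^\bw .
\end{equation}

Consider the boxes
\[
B^\sharp:=\left\{(\xi,v-M\delta^2):|\xi-\delta^\sharp|\leq2/N,\ r(2\pi)/4\leq|\ee^v|\leq4r(b)\right\}.
\]
On $B^\sharp$ we have $\beta\leq\max\{b\ee^{-\delta^2},7\}+\mathrm o(1)<b-\delta^2$, and $|t|$ increases along the relevant half-line. Hence $B^\sharp\subset\mathcal U^\sharp$. By~\eqref{eq:height} we also have $\Phi^\bw(B^\bw)\subset\hh_{b+1}$.

A bounded holomorphic function on $B^\sharp$, periodic in $v$, can be composed with $\bq^\sharp$ by expanding it in powers of $\xi-\delta^\sharp$. The result lies in $\mathcal W_b$, its norm is at most $C$ times the bound, and it is holomorphic in all data. The same applies to the $v$-derivative of the function. In particular
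\[
T_\phi:=\Phi^\bw\circ\bq^\bw\qquad\text{satisfies}\qquad\|T_\phi-T_0\|\leq N^C\|\phi\|_b .
\]

\subsection{The reduced equation}

Let $\psi$ be a collection of $2k$ maps of the form~\eqref{eq:horn}, with $|\psi|_{b+1}$ small enough. Collecting all horns, define
\[
\Xi_\psi(\phi):=\Pi\,\Lambda_\phi[\psi\circ\Phi^\bw,\Phi^\fw]\in\mathcal Y_b .
\]
The above shows that there is a moderate $\mathfrak m\geq N$ such that $\Xi_\psi$ is holomorphic on the ball $\{\|\phi\|_b<1/\mathfrak m\}$, where
\begin{equation}\label{eq:Xibounds}
\Xi_\id(0)=0,\qquad\|\Xi_\id\|\leq1,\qquad\|\Xi_\psi-\Xi_\id\|\leq C|\psi|_{b+1}.
\end{equation}

Laurent coefficients can be read on any circle, and we choose $\mathcal C:=\{|w|=2r(2\pi)\}$. For $\ee^v$ near $\mathcal C$, formulas~\eqref{eq:chart} and~\eqref{eq:height} show that the whole arc lies in $\mathcal H$ and that $\Im T_\phi>0.99R$. Lemma~\ref{lem:integrals}~(3) and~\eqref{eq:chain} then give
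\begin{equation}\label{eq:Xi}
\Xi_\psi(\phi)=\Pi\bigl((\log\psi_\phi'-\log\psi')\circ T_\phi\big|_{\mathcal C}\bigr).
\end{equation}

\begin{prop}\label{prop:reduction}
Let $\|\phi\|_b$ be small enough. Let $\chi$ be holomorphic and $1$-periodic on $\{\Im\zeta>0.99R\}$, with limit $0$ at $\ii\infty$. If $\Pi(\chi\circ T_\phi|_{\mathcal C})=0$ then $\chi=0$. Consequently
\[
\Xi_\psi(\phi)=0\iff\psi_\phi=\psi .
\]
\end{prop}

\begin{proof}
Write $\chi(\zeta)=\tilde\chi(\ee^{2\ii\pi\zeta})$ with $\tilde\chi$ holomorphic on a disc. By Cauchy's estimate $T_\phi-T_0$ is $C^1$-small in $v$ along $\mathcal C$. Hence $\ee^{2\ii\pi T_\phi}$ maps $\mathcal C$ onto the positively oriented boundary of a Jordan domain $\Omega$ in this disc. If $(\chi_n)$ are the Fourier coefficients of $\chi\circ T_\phi$ on $\mathcal C$, then Stokes' formula yields
\[
\iint_\Omega|\tilde\chi'|^2=\frac1{2\ii}\oint_{\partial\Omega}\overline{\tilde\chi}\,\dd\tilde\chi=\pi\sum_{n\leq0}n|\chi_n|^2\leq0 .
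\]
Thus $\chi$ is constant, hence zero. The equivalence follows from~\eqref{eq:Xi}, since a map~\eqref{eq:horn} is determined by its derivative.
\end{proof}

\section{Synthesis}\label{sec:synthesis}

\subsection{Realization of a modulus}

The next lemma is proved in Section~\ref{subsec:proofs}. The computation is of the kind performed by P.~\textsc{Elizarov}~\cite{Eli}.

\begin{lem}\label{lem:linear}
The operator $\mathcal L:=\DD\Xi_\id(0):\mathcal N_b\to\mathcal Y_b$ is invertible, and $\|\mathcal L^{-1}\|$ is moderate.
\end{lem}

We enlarge $\mathfrak m$ so that it is independent of $b\in[8,16]$ and satisfies $\|\mathcal L^{-1}\|\leq\mathfrak m$, and so that the previous statements apply when $\|\phi\|_b<1/\mathfrak m$.

\begin{prop}\label{prop:synthesis}
Let $b\in[8,16]$ and $|\psi|_{b+1}\leq\mathfrak m^{-6}$.
\begin{enumerate}
\item There is a unique $\phi$ with $\|\phi\|_b\leq\mathfrak m^{-4}$ and $\psi_\phi=\psi$. It satisfies $\|\phi\|_b\leq C\mathfrak m|\psi|_{b+1}$, and $\DD\Xi_\psi(\phi)$ is invertible.
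\item Let $P$ be a collection of functions like $\chi$ in Proposition~\ref{prop:reduction}, one for each horn, such that
\[
\Pi\bigl((P'/\psi')\circ T_\phi\big|_{\mathcal C}\bigr)\in\mathcal Y_b .
\]
(This holds if $P$ is holomorphic on $\hh_{b+1}$.) Then there is a unique $\dot\phi\in\mathcal N_b$ whose variation $\dot F$ at $\phi$ satisfies $\per(\dot F)=P$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By~\eqref{eq:Xibounds} and Cauchy's estimate, $\|\DD\Xi_\psi-\mathcal L\|\leq C\mathfrak m^{-2}$ on the ball of radius $\mathfrak m^{-4}$. Thus $\DD\Xi_\psi$ is invertible there, and $\phi\mapsto\phi-\mathcal L^{-1}\Xi_\psi(\phi)$ is $\frac12$-Lipschitz. This map moves $0$ by at most $C\mathfrak m|\psi|_{b+1}$, so that it preserves the ball. Apply Banach's theorem and Proposition~\ref{prop:reduction}.

(2) Differentiate~\eqref{eq:Xi} at a point where $\psi_\phi=\psi$. By Lemma~\ref{lem:period}~(2),
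\[
\DD\Xi_\psi(\phi)\dot\phi=\Pi\Bigl(\frac{\per(\dot F)'}{\psi'}\circ T_\phi\Big|_{\mathcal C}\Bigr).
\]
Conclude with the invertibility of this operator and with Proposition~\ref{prop:reduction}, applied to $\chi:=(\per(\dot F)-P)'/\psi'$.
\end{proof}

\subsection{Time translations}

A translation with large imaginary part does not act on $\mathcal N_b$. We handle it in small steps.

\begin{cor}\label{cor:translation}
Let $\phi$ and $\tilde\phi$ be bounded by $1$ on $\{|w|<r(15)\}$, with $\psi_{\tilde\phi}=\psi_\phi^\tau$ for some $\tau\in\cc$.
\begin{enumerate}
\item We have $\tilde\phi=\phi^\tau$.
\item Let $\eta,\tilde\eta\in\mathcal N_{14}$. If the variations of $F$ at $\tilde\phi$ in the directions $\eta^\tau$ and $\tilde\eta$ have the same periods, then $\tilde\eta=\eta^\tau$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Both $\phi$ and $\tilde\phi$ are exponentially small in $\mathcal N_{14}$. By Lemma~\ref{lem:integrals}, so are $|\psi_\phi|_{13}$ and $|\psi_\phi^\tau|_{13}$. The same holds for $|\psi_\phi^{\theta\tau}|_{13}$ when $\theta\in[0,1]$, because the half-plane $\hh_{13}-\theta\tau$ is contained in $\hh_{13}$ or in $\hh_{13}-\tau$.

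Proposition~\ref{prop:synthesis} realizes $\psi_\phi^{\theta\tau}$ by an exponentially small $\phi_{(\theta)}\in\mathcal N_{12}$. By uniqueness $\phi_{(0)}=\phi$ and $\phi_{(1)}=\tilde\phi$. If $\sigma:=(\theta'-\theta)\tau$ has modulus at most $1$, then $\|\phi_{(\theta)}^{\sigma}\|_{11}\leq\|\phi_{(\theta)}\|_{12}$. Uniqueness at level $11$ gives $\phi_{(\theta')}=\phi_{(\theta)}^\sigma$, and finitely many such steps prove the claim.

(2) Let $P$ be the period of the variation at $\phi$ in the direction $\eta$. The period at $\phi^\tau$ in the direction $\eta^\tau$ is $P(\cdot-\tau)$. By hypothesis and Lemma~\ref{lem:integrals}~(2), both are holomorphic on $\hh_{13}$, hence so is every $P(\cdot-\theta\tau)$. Repeat the argument, using Proposition~\ref{prop:synthesis}~(2) at $\phi_{(\theta)}$.
\end{proof}

\subsection{Proof of the lemmas}\label{subsec:proofs}

\subsubsection{Proof of Lemma~\ref{lem:crossing}}

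By~\eqref{eq:chart} the leaves solve
\[
\frac{\dd v}{\dd\xi}=-M\bigl(2\xi+G(\xi,v)\bigr),\qquad G:=-\frac{2\ii\pi}M\,\frac g{1+g}\,\frac{\dd t}{\dd\xi}.
\]
Write $G(\xi,v)=\mathcal G(\xi,v,\phi^+(\ee^v))$, where in $\mathcal G(\xi,v,A)$ the values of the $\phi_l^+$ have been replaced by an independent variable $A\in\cc^k$. By the choice of $\delta$, the function $\mathcal G$ is holomorphic in $(\xi,v,A,a)$ for
\[
|\xi|<4\delta,\qquad|\ee^v|>r(2\pi)\ee^{-2|M|\delta^2},\qquad|A|+\|a\|_b\text{ small enough}.
\]
It is periodic in $v$ and bounded by $N^C(|A|+\|a\|_b)$.

Let $\mathcal Z$ be the Banach algebra of continuous maps $[-\delta,\delta]\to\mathcal W_b$. Put $A(x):=\phi^+(w\ee^{-Mx^2})$ and $A^\flat(x):=(A(x)-A(0))/x$, with $A^\flat(0):=0$. For $n\geq1$ we have
\[
|\ee^{-nMx^2}-1|\leq\sqrt{2n|M|}\,|x|,\qquad\int_\rr|\ee^{-nMx^2}|\,\dd x\leq Cn^{-1/2}.
\]
Summing over $n$, we see that $A,A^\flat\in\mathcal Z^k$ and
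\begin{equation}\label{eq:half}
\|A\|_{\mathcal Z}+\|A^\flat\|_{\mathcal Z}+\int_{-\delta}^\delta\|\partial_vA(x)\|_{\mathcal W_b}\,\dd x\leq C\sqrt N\,\|\phi\|_b .
\end{equation}

Let $(\mathcal M\eta)(x):=\int_0^1\eta(\theta x)\,\dd\theta$. We look for the arc in the form $(\xi(x),v-Mx^2)$ with
\[
\xi(x)=\xi_0+x(1+\mathcal M\eta(x)),\qquad(\xi_0,\eta)\in\mathcal W_b\times\mathcal Z,
\]
so that $\xi'=1+\eta$. The arc lies in a leaf when $(2\xi+G)\xi'=2x$. This follows from the two equations
\begin{equation}\label{eq:arc}
2\xi_0+G(\xi_0,v)=0,\qquad(1+\eta)(1+\mathcal M\eta+B)=1,
\end{equation}
where $2xB(x):=G(\xi(x),v-Mx^2)-G(\xi_0,v)$. Explicitly,
\[
2B=(1+\mathcal M\eta)\,[\partial_\xi\mathcal G]-Mx\,[\partial_v\mathcal G]+A^\flat\cdot[\partial_A\mathcal G].
\]
The brackets denote mean values on the segment joining $(\xi_0,v,A(0))$ to $(\xi(x),v-Mx^2,A(x))$.

Expand $\mathcal G$ in powers of $(\xi,A)$. For $\|\xi_0\|<\delta/2$ and $\|\eta\|<1/2$, we find that $G(\xi_0,\cdot)\in\mathcal W_b$ and $B\in\mathcal Z$ are holomorphic in $(\xi_0,\eta,a)$. By~\eqref{eq:half} their norms are at most $N^C\|a\|_b$.

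The operator $\id+\mathcal M$ has the bounded inverse $\eta\mapsto\eta-\int_0^1\theta\,\eta(\theta\,\cdot)\,\dd\theta$, as one checks on monomials in $x$. So~\eqref{eq:arc} can be written
\[
\xi_0=-\tfrac12G(\xi_0,\cdot),\qquad\eta=-(\id+\mathcal M)^{-1}\bigl(\eta\,\mathcal M\eta+(1+\eta)B\bigr).
\]
The right-hand side is a contraction of a fixed small ball. Its fixed point is holomorphic in $a$ and has norm at most $N^C\|a\|_b$.

Set $\xi^\sharp:=\xi(\delta^\sharp)$. The variational equation gives
\[
J=-M\int_{-\delta}^\delta\bigl(\partial_v\mathcal G+\partial_A\mathcal G\cdot\partial_vA(x)\bigr)(1+\eta(x))\,\dd x,
\]
with $\mathcal G$ evaluated along the arc. By~\eqref{eq:half} this integral converges in $\mathcal W_b$, holomorphically in $a$ and with the required bound. \qed

\subsubsection{Proof of Lemma~\ref{lem:linear}}

By~\eqref{eq:Xi} we have $\mathcal L\dot\phi=\Pi(\dot\psi'\circ T_0)$. Since $\Phi^\fw-\Phi^\bw=\int g\,\dd s$ along solutions,
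\[
\dot\psi(\zeta)=\int_\rr\dot g(\zeta+s,s)\,\dd s .
\]
On this line, with $\zeta=T_0(v)$ and $w=\ee^v$, we have $w_+=w\,\ee^{M(y-1-\log y)}$. A monomial of degree $n$ in $\dot\phi^-$ contributes a multiple of $w^{-n}$, which $\Pi$ cancels.

Take now $\dot\phi_l^+=w^n$ and put $\gamma:=(l-k-1)/k$. We have
\[
z^{l-k-1}=z_*^{l-k-1}y^{-\gamma},\qquad\dd t=-\frac M{2\ii\pi}\Bigl(1+\frac{\mu_0z_*^k}y\Bigr)\dd y .
\]
The variable $My$ runs downwards, at a distance $\OO(\ln|t|)$ from a vertical line of the right half-plane. For large $N$ the decay of $y^{-nM}$ allows us to straighten this path. Hankel's formula then gives
\[
\dot\psi\circ T_0=Mz_*^{l-k-1}\bigl(I(nM,\gamma)+\mu_0z_*^kI(nM,\gamma+1)\bigr)w^n,\qquad I(\alpha,\gamma):=\frac{\alpha^{\alpha+\gamma-1}\ee^{-\alpha}}{\Gamma(\alpha+\gamma)}.
\]
By Stirling's formula $I(\alpha,\gamma)=(2\pi\alpha)^{-1/2}(1+\OO(1/\alpha))$. Hence
\[
\dot\psi'\circ T_0=\ii\sqrt{2\pi nM}\;\lambda_{n,l}\;z_*^{l-k-1}\,w^n .
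\]
Here $\lambda_{n,l}=1+\OO(1/N)$ uniformly in $n$, and $\lambda_{n,l}$ is the same for all upper horns.

These horns correspond to the $k$ values of $z_*$, which differ by the $k^{\text{th}}$ roots of unity. The Vandermonde matrix $(z_*^{l-k-1})_{z_*,l}$ therefore has a moderate inverse. The factor $\sqrt n$ is comparable to the ratio between the weights of $\mathcal N_b$ and $\mathcal Y_b$. Lower horns determine $\dot\phi^-$ in the same way, and monomials span a dense subspace. \qed

\section{Normalization and Rigidity Theorems}\label{sec:unfoldings}

\subsection{The central germ}

Let $f_\eps$ be an unfolding, holomorphic on a disc $D$. By~(F1) we may assume that $f_0$ is prepared. Let $\psi$ be its horn maps. Since $17<2\pi\ee$, the half-plane $\hh_{17}$ recedes linearly with $N$. For large $N$ the quantity $|\psi|_{17}$ is therefore exponentially small, and the complete orbits labeled by $\zeta\in\hh_{17}$ stay in $D$.

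Proposition~\ref{prop:synthesis} provides $\phi_0\in\mathcal N_{16}$ with $\psi_{\phi_0}=\psi$, and its conclusions hold at $\phi_0$ for every level $b\in[8,16]$. Let $F:=F_{\phi_0}$ and $T:=T_{\phi_0}$. By~(F3) some $h_0=z+\OO(z^{k+2})$ satisfies $h_0\circ F=f_0\circ h_0$. This proves the Normalization Theorem without parameters.

We now replace $f_\eps$ by $h_0^{\circ-1}\circ f_\eps\circ h_0$, so that $f_0=F$. This may shrink the domain, so we keep the long iterates
\[
f_\eps^{[2m]}:=h_0^{\circ-1}\circ f_\eps^{\circ2m}\circ h_0
\]
computed with the original family on $D$. From now on $\Phi^\sharp$ refers to $\phi_0$.

\subsection{The matching equation}

Fix $b\in[15,16]$. Truncate the boxes $B^\sharp$ to $\{|\Im v|\leq12\}$, and let
\[
\mathcal R:=\{\ln r(2\pi)\leq\Re v\leq\ln r(b),\ |\Im v|\leq10\}.
\]
Choose an open vertical half-strip $Q\subset\hh_{17}$, of finite width greater than $1$, which contains $\Phi^\bw(B^\bw)$. Given a small $\rho>0$, take $m$ so large that the images of the boxes under $\pi^\sharp$ lie in $D_{\rho/2}$, as well as the points
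\[
z_{-j}(\zeta)=(\Phi^\bw)^{\circ-1}(\zeta-j),\qquad z_j(\zeta)=(\Phi^\fw)^{\circ-1}(\psi(\zeta)+j)\qquad(\zeta\in Q,\ j\geq m).
\]
The map $f_\eps^{[2m]}$ is holomorphic near each $(z,\eps)=(z_{-m}(\zeta),0)$, where its value is $z_m(\zeta)$.

Let $(\eps,h,a)$ be close to $(0,\id,\phi_0)$, with $h$ holomorphic on $D_\rho$ and $a\in\mathcal A_b$. Define two first-integrals of $(E_a)$ on the boxes by
\[
K^\fw:=\Phi^\fw\circ h\circ\pi_a^\fw-m,\qquad K^\bw:=\Phi^\fw\circ f_\eps^{[2m]}\circ h\circ\pi_a^\bw-m .
\]
Their \textbf{mismatch} is the function on $\mathcal R$
\[
\mathcal E(\eps,h,a):=\Lambda_a[K^\bw,K^\fw].
\]
By~\eqref{eq:pi},
\begin{equation}\label{eq:base}
(K^\bw,K^\fw)=(\psi\circ\Phi^\bw,\Phi^\fw)\qquad\text{at }(0,\id,\phi_0).
\end{equation}

\begin{lem}\label{lem:matching}
Let $h$ and $a$ be polynomial in $\eps$, with coefficients respectively holomorphic on $D_\rho$ and in $\mathcal A_b$, and equal to $(\id,\phi_0)$ at $\eps=0$. Assume that near $z=0$
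\begin{equation}\label{eq:defect}
h\circ F_a-f_\eps\circ h=\df+\OO(\eps^{n+1}),
\end{equation}
with $\df$ homogeneous of degree $n\geq1$ in $\eps$.
\begin{enumerate}
\item If $\df=0$ then $\mathcal E=\OO(\eps^{n+1})$ on $\mathcal R$.
\item If $\df=\OO(z^{2k+2})$ then $P:=\per(\df)$ extends to $\{\Im\zeta>0.99R\}$, and $(P'/\psi')\circ T$ extends holomorphically from $\mathcal C$ to $\{2r(2\pi)\leq|w|<r(b)\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Q':=Q\cap\{\Im\zeta>0.99R\}$. For $\zeta\in Q'$, Lemma~\ref{lem:integrals}~(3) shows that the flow $F_a^{\circ2m}$ from time $-m$ to time $m$ is holomorphic near $(z,\eps)=(z_{-m}(\zeta),0)$. Put
\[
\kappa^\fw:=\Phi^\fw\circ h\circ F_a^{\circ2m}\circ z_{-m}-m,\qquad\kappa^\bw:=\Phi^\fw\circ f_\eps^{[2m]}\circ h\circ z_{-m}-m .
\]
Both equal $\psi$ at $\eps=0$, and their Taylor coefficients in $\eps$ are holomorphic on $Q'$. For large $\Im\zeta$ the whole orbit is near $0$, and summing~\eqref{eq:defect} along it gives
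\begin{equation}\label{eq:telescope}
\kappa^\fw-\kappa^\bw=P_m+\OO(\eps^{n+1}),\qquad P_m:=\sum_{j=-m}^{m-1}(\Phi^\fw)'(z_{j+1})\,\df(z_j).
\end{equation}
Thus $P_m$ extends to the connected set $Q'$, where the first equality remains true.

Let $v\in\mathcal R$ with $\ee^v$ near $\mathcal C$. At $\eps=0$, the arc of Lemma~\ref{lem:crossing} and the paths defining $\pi^\sharp(\bq^\sharp(v))$ all lie on the graph of a single solution over $\{|\Im s|<0.02R\}$. Their concatenation is homotopic in that graph to the path over $[-m,m]$. Hence $\pi_a^\fw=F_a^{\circ2m}\circ\pi_a^\bw$ after continuation along the arc, for all small $\eps$. This means that $K^\fw=\kappa^\fw\circ(\kappa^\bw)^{\circ-1}\circ K^\bw$. By~\eqref{eq:chain} and~\eqref{eq:telescope},
\begin{equation}\label{eq:mismatch}
\mathcal E(v)=\frac{P_m'}{\psi'}(T(v))+\OO(\eps^{n+1}).
\end{equation}
The Taylor coefficients of $\mathcal E$ are continuous on $\mathcal R$ and holomorphic inside. This proves~(1).

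For~(2), the remainder of the period is
\[
P-P_m=\sum_{j\geq m}(\Phi^\fw)'(z_{j+1})\,\df(z_j)+\psi'\sum_{j<-m}(\Phi^\bw)'(z_{j+1})\,\df(z_j).
\]
It involves only points of $D_{\rho/2}$, so that it is holomorphic on the whole of $Q\supset T(\mathcal R)$. Hence $P$ extends to $Q'$ and, by~\eqref{eq:mismatch}, the function $(P'/\psi')\circ T$ extends inside $\mathcal R$. Both $Q'$ and $\mathcal R$ cover more than one period, which gives the claim.
\end{proof}

\subsection{Formal solution}

We say that $h$ is \textbf{normalized} if $h-\id$ is $\OO(z^\nu)$ and has no term in $z^{k+1}$.

\begin{prop}\label{prop:formal}
The equation $\hat h\circ F_{\hat a}=f_\eps\circ\hat h$ has a unique solution, as a formal series in $\eps$ starting with $(\id,\phi_0)$, such that $\hat h$ is normalized with coefficients in $\cc\{z\}$ and $\hat a$ has coefficients in $\mathcal A_{15}$. Moreover all the coefficients of $\hat h$ are holomorphic on a common disc.
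\end{prop}

\begin{proof}
Adding to $(h,a)$ a term $(u,\dot a)$ of degree $n$ in $\eps$ replaces $\df$ in~\eqref{eq:defect} by $\df+\mathcal Du+\dot F$. We first check that
\begin{equation}\label{eq:injective}
(u,\dot a)\longmapsto\mathcal Du+\dot F\quad\text{is injective}
\end{equation}
for $\id+u$ normalized and $\dot a\in\mathcal A_{15}$. On the kernel, Lemma~\ref{lem:jets} gives $\dot\mu=0$, $\dot c=0$ and $u=\OO(z^{k+2})$. Then $\per(\dot F)=0$ by Lemma~\ref{lem:period}, so that $\dot\phi=0$ by Proposition~\ref{prop:synthesis}~(2), and finally $u=0$. Uniqueness follows.

For existence, pick levels $16=b_1>b_2>\cdots>15$. Assume that~\eqref{eq:defect} holds at order $n$, the coefficients of $a$ being in $\mathcal A_{b_n}$. By Lemma~\ref{lem:jets} we can arrange that $\df=\OO(z^{2k+2})$. Apply Lemma~\ref{lem:matching}~(2) with $b:=b_n$ and a small enough radius $\rho$. It shows that each coefficient of $\per(\df)$ satisfies the hypothesis of Proposition~\ref{prop:synthesis}~(2) at level $b_{n+1}$. Hence some $\dot\phi$ with coefficients in $\mathcal N_{b_{n+1}}$ achieves $\per(\df+\dot F)=0$. Lemma~\ref{lem:period}~(1) then provides $u=\OO(z^{k+2})$ with $\df+\mathcal Du+\dot F=0$, which completes the step.

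Finally, fix petals of $F$ inside a disc on which $f_\eps$, $F_a$ and their inverses are holomorphic. The identity
\begin{equation}\label{eq:transport}
\hat h=f_\eps^{\circ-j}\circ\hat h\circ F_{\hat a}^{\circ j}
\end{equation}
extends each coefficient of $\hat h$ to the attracting petals when $j\to+\infty$, and to the repelling ones when $j\to-\infty$. The petals contain $2k$ sectors covering a punctured disc. The extensions agree near $0$, hence on the overlaps of these sectors.
\end{proof}

\subsection{Convergence}

Fix $\rho$ so that $\overline{D_{2\rho}}$ lies in the disc just found, take $b:=15$, and fix $m$ accordingly. Let $\mathcal O_\rho$ be the Banach space of functions continuous on $\overline{D_\rho}$ and holomorphic inside. We define a holomorphic map $\Psi=(\Psi_1,\Psi_2,\Psi_3)$ of $(\eps,h,a)$ near $(0,\id,\phi_0)$, where $h\in\mathcal O_\rho$ is normalized and $a\in\mathcal A_{15}$. Each component will vanish on the formal solution. We write $\DD$ for the differential with respect to $(h,a)$ at the base point, and $(u,\dot a)$ for its argument.

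\subsubsection{Regularity of $h$}

Cut $\partial D_{2\rho}$ into arcs $\gamma_i$, each compactly contained in a petal. Choose $j_i\in\zz$, positive for attracting petals and negative for repelling ones, such that $F^{\circ j_i}(\gamma_i)\subset D_{\rho/2}$. Set
\[
\Psi_1(z):=h(z)-\frac1{2\ii\pi}\sum_i\int_{\gamma_i}\frac{f_\eps^{\circ-j_i}\circ h\circ F_a^{\circ j_i}(z')}{z'-z}\,\dd z'\ \in\mathcal O_\rho .
\]
It vanishes on the formal solution by~\eqref{eq:transport} and Cauchy's formula. The integrals are bounded holomorphic functions on $D_{3\rho/2}$. By Montel's theorem, $\DD\Psi_1(u,\dot a)$ equals $u$ plus a compact operator.

\subsubsection{Regularity of $a$}

Choose a smooth function $\vartheta$ supported in $(-10,10)$, with $\sum_{j\in\zz}\vartheta(\cdot+2\pi j)=1$. For a function $\varphi$ on the side $\{\Re v=\ln r(15)\}$ of $\mathcal R$, define
\[
\langle\varphi\rangle(v):=\sum_{j\in\zz}\vartheta(\Im v+2\pi j)\,\varphi(v+2\ii\pi j).
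\]
This function is periodic. The operation fixes periodic functions and commutes with multiplication by them. Collecting all horns, set
\[
\Psi_2:=\Pi\langle\mathcal E(\eps,h,a)\rangle .
\]
It vanishes on the formal solution, by Lemma~\ref{lem:matching}~(1) applied to its truncations.

To see that $\Psi_2$ is holomorphic with values in $\mathcal Y_{15}$, expand
\[
\log(2\ii\pi\,\partial_vK^\sharp)(\xi,v-M\delta^2)=\sum_{j\geq0}\ell_j^\sharp(v)\,(\xi-\delta^\sharp)^j .
\]
Then
\[
\langle\mathcal E\rangle=J+\sum_j\langle\ell_j^\fw\rangle\,(\xi^\fw-\delta)^j-\sum_j\langle\ell_j^\bw\rangle\,(\xi^\bw+\delta)^j .
\]
By Cauchy's estimate $\langle\ell_j^\sharp\rangle$ has $C^2$ norm at most $CN^j$, while $\|\xi^\sharp-\delta^\sharp\|\leq N^{-2}$. Hence the series converge normally in the algebra of Fourier series on $\{|w|=r(15)\}$ with weight $(1+|n|)^{1/2}$. The projection $\Pi$ maps this algebra continuously to $\Pi\mathcal W_{15}$.

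Let us compare $\DD\Psi_2(u,\dot a)$ with $\DD\Xi_\psi(\phi_0)\dot\phi$. The directions $\dot\mu$ and $\dot c$ contribute an operator of finite rank. Both maps are given by formula~\eqref{eq:Lambda}, with the same first-integrals at the base point by~\eqref{eq:base}. Therefore the variations of $J$ and $\xi^\sharp$ contribute the same terms to both.

The remaining terms come from the variations of the first-integrals. These are bounded holomorphic functions on the boxes, and the estimates above use only their restrictions to relatively compact subdomains. By Montel's theorem these terms are compact operators. Thus $\DD\Psi_2(u,\dot a)$ equals $\DD\Xi_\psi(\phi_0)\dot\phi$ plus a compact operator.

\subsubsection{Conclusion}

Let $\Psi_3:=h\circ F_a-f_\eps\circ h\in\mathcal O_{\rho/2}$. Since $\DD\Xi_\psi(\phi_0)$ is invertible, the operator $(\DD\Psi_1,\DD\Psi_2)$ is Fredholm. By~\eqref{eq:injective}, $\DD\Psi_3$ is injective on its finite-dimensional kernel. It follows that $\DD\Psi$ has a bounded left inverse $\mathcal S$.

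By the implicit function theorem, the equation $\mathcal S\circ\Psi=0$ has a holomorphic solution $\eps\mapsto(h_\eps,a(\eps))$ through the base point, and its Taylor series is the only formal solution through that point. This series must be $(\hat h,\hat a)$. Hence $\Psi_3(\eps,h_\eps,a(\eps))=0$. Since $\|\phi(\eps)\|_{15}<1$ for small $\eps$, the family $a(\eps)$ is admissible. The Normalization Theorem is proved. \qed

\subsection{Rigidity}

We normalize the conjugacy by a flow and then argue order by order, as is done for vector fields in~\cite{KR}.

By~(F1) we have $\tilde\mu(0)=\mu_0$. After a rotation of $\tilde a$, which preserves admissibility, we may assume that $h_0=z+\tau_0z^{k+1}+\cdots$. At $\eps=0$ the coefficient of $z^{k+1}$ in $h_\eps\circ(\Sigma_{a(\eps)}^\tau)^{\circ-1}$ is $\tau_0-\tau$. Thus a unique holomorphic $\tau(\eps)$, with $\tau(0)=\tau_0$, makes this map normalized. Call it $h_\eps^\flat$. It conjugates $F_{a^\flat}$ to $F_{\tilde a}$, where $a^\flat(\eps):=a(\eps)^{\tau(\eps)}$.

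By~(F3) and Corollary~\ref{cor:translation}~(1) we have $a^\flat(0)=\tilde a(0)$, and then $h_0^\flat=\id$. Assume that $h^\flat-\id$ and $a^\flat-\tilde a$ are $\OO(\eps^n)$. Let $u$ and $\dot a$ be their coefficients on a monomial of degree $n$. The conjugacy equation gives $\mathcal Du+\dot F=0$. As in the proof of~\eqref{eq:injective}, we get $\dot\mu=0$, $\dot c=0$ and $\per(\dot F)=0$.

Now $\dot\phi=\eta^{\tau_0}-\tilde\eta$, where $\eta$ and $\tilde\eta$ are Taylor coefficients of $\phi(\eps)^{\tau(\eps)-\tau_0}$ and of $\tilde\phi(\eps)$. Both lie in $\mathcal N_{14}$. Corollary~\ref{cor:translation}~(2) gives $\dot\phi=0$, and then $u=0$. By induction $h^\flat=\id$ and $a^\flat=\tilde a$, which is the Rigidity Theorem. \qed

\section{Corollaries}\label{sec:corollaries}

\subsection{Resonant germs and saddles}\label{subsec:saddles}

\subsubsection{Normalization of the holonomy}

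Let $\omega:=\ee^{-2\ii\pi p/q}$. Let $g_\eps$ be a marked unfolding with $g_0'(0)=\omega$, such that $g_0^{\circ q}$ has codimension $kq$. Apply the Normalization Theorem to $g_\eps^{\circ q}$, with $\nu=1$, with $kq$ in place of $k$, and with $pN_\pm\equiv\pm1\pmod q$. In the new coordinate $g_\eps$ commutes with $F_{a(\eps)}$. The Rigidity Theorem gives
\[
g_\eps=\omega\,\Sigma_a^\tau,\qquad a=\omega_*(a^\tau).
\]
The second identity says that $\omega z(\cdot+\tau)$ is a solution whenever $z(\cdot)$ is. Therefore $\Sigma_a^{q\tau}=g_\eps^{\circ q}=\Sigma_a^1$. At $\eps=0$ the coefficient of $z^{kq+1}$ in $\Sigma_a^\sigma$ is $\sigma$, so that $q\tau(\eps)=1$ by the implicit function theorem.

Since $\omega^{N_\pm}=\ee^{\mp2\ii\pi/q}$, the identity $a=\omega_*(a^{1/q})$ means that $c_l$ and $\phi_l^\pm$ vanish unless $l=1+qj$. We relabel them by $j$, and substitute
\[
x:=\ee^{2\ii\pi qs},\qquad y:=z\,\ee^{-2\ii\pi ps}.
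\]
Then $z^q=u$, the functions $w_\pm$ become the announced monomials, and $(E_a)$ becomes the foliation of~\eqref{eq:saddle}. Its holonomy on $\{x=1\}$ is $\omega\Sigma_a^{1/q}=g_\eps$. This proves the last assertion of the Saddle Corollary.

\subsubsection{From holonomies to foliations}

We recall the argument of J.-F.~\textsc{Mattei} and R.~\textsc{Moussu}~\cite{MM}, to make it clear that it allows parameters (see also~\cite{RC}).

The singular point of $X_\eps$ and its separatrices depend holomorphically on $\eps$, and we straighten them. The foliation is then given by $x\partial_x+yA_\eps(x,y)\partial_y$. Let $\lambda(\eps):=A_\eps(0,0)$. Replace $x$ by $xU(y)$, where $yU'/U=1/\lambda-1/A_\eps(0,y)$, and rescale $x$. The foliation becomes
\[
\frac{\dd y}{\dd x}=\frac yx\bigl(\lambda(\eps)+xB_\eps(x,y)\bigr),\qquad|x|\leq2 .
\]
The normal form~\eqref{eq:saddle} with conjugate holonomy has the same shape. It has the same $\lambda(\eps)$, since the multipliers agree and $\lambda(0)=-p/q$.

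Let $0<|x|\leq1$ and let $y$ be small. Follow the leaf of the normal form through $(x,y)$ radially up to the unit circle, then along the circle to $\{x=1\}$, turning at most once. This multiplies $y$ by $x^{-\lambda}\ee^{\OO(1)}$, which is bounded because $\Re\lambda<0$. Apply $h_\eps$, and come back over the same path in the other foliation.

The result $(x,H_\eps(x,y))$ is single-valued, because $h_\eps$ conjugates the holonomies. Both $H_\eps/y$ and its inverse are bounded. By Riemann's theorem we obtain a biholomorphism across $\{x=0\}$, holomorphic in $\eps$.

\subsubsection{Uniqueness}

An equivalence between two families~\eqref{eq:saddle}, preserving each axis, induces a marked conjugacy between their holonomies, hence between their period maps. By the Rigidity Theorem the equations differ by a map $(z,s)\mapsto(\omega'z,s-\tau)$ with $\omega'^{kq}=1$. This is the linear map
\[
(x,y)\longmapsto(\ee^{-2\ii\pi q\tau}x,\ \omega'\ee^{2\ii\pi p\tau}y),
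\]
which has the required form. The converse is clear. \qed

\subsection{Real normal forms}

Assume that $N_+=N_-$, that $f_\eps(z)$ is real for real $(z,\eps)$, and that $f_0=z+\alpha z^{k+1}+\cdots$ with $\alpha>0$. Then $f_0$ can be prepared by a real change of coordinate, and $\mu_0\in\rr$.

Let $a^*$ have coefficients $\bar\mu$, $\bar c$ and $w\mapsto\overline{\phi_l^\mp(\bar w)}$. We have $F_{a^*}(z)=\overline{F_a(\bar z)}$. The objects $\phi_0$, $h_0$ and $(\hat h,\hat a)$ of Section~\ref{sec:unfoldings} are unique, hence invariant under this conjugation. So $h_\eps$ is real and $a(\eps)^*=a(\eps)$ for real $\eps$.

We can now prove the Hopf Corollary. The passage from return maps to foliations was carried out for $k=1$ in~\cite{Arr}. Complexify the plane so that its real points are $\{y=\bar x\}$. By a real change of coordinates, send the two complex separatrices to the axes. A further real change $(x,y)\mapsto(xU(y),y\bar U(x))$, with $U$ as above and $U(0)=1$, makes $\dd\log y/\dd\log x$ constant on both axes. With $x=z\ee^{2\ii\pi s}$ and $y=z\ee^{-2\ii\pi s}$, the foliation becomes
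\begin{equation}\label{eq:focus}
\frac{\dd\log z}{\dd s}=\varkappa(\eps)+xyB_\eps(x,y),\qquad\varkappa(0)=0 .
\end{equation}
This equation is real and invariant under $(z,s)\mapsto(-z,s+\frac12)$.

Let $g_\eps$ be the opposite of its flow from time $0$ to time $\frac12$. Its square is the return map, and we can ensure $\alpha>0$ by exchanging $x$ and $y$. Apply Section~\ref{subsec:saddles} to $g_\eps$, with $(p,q)=(1,2)$ and $N_\pm=N$ odd. The conjugacy $h_\eps$ is real, and $(E_a)$ is the equation of the Hopf Corollary, with $(\rho,\theta)=(z,2\pi s)$ and $\phi_j=\phi_j^-$. It is also of the form~\eqref{eq:focus}.

Take a point of a small polydisc with $xy\neq0$, and choose $(z,s)$ with $|\Re s|\leq1$. Follow its leaf over the segment from $s$ to $0$. Since $|xy|=\max\{|x|,|y|\}^2\ee^{-4\pi|\Im s|}$ and $\varkappa$ is small, the leaf stays near the origin and $z$ is multiplied by $\ee^{-\varkappa s+\OO(1)}$. Apply $h_\eps$ and come back in the other foliation.

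The new value of $z$ is $zV$, where $V$ and $1/V$ are bounded. Because $h_\eps$ conjugates the maps $g_\eps$, the function $V$ is invariant under $(z,s)\mapsto(-z,s+\frac12)$. It is therefore a function of $(x,y,\eps)$. It extends holomorphically across the axes and is real on real points. The map $(x,y)\mapsto(Vx,Vy)$ is the required change of coordinates. \qed

\end{document}
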